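\documentclass[12pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage{fullpage,amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Lb}{\mathbb{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\ep}{\varepsilon}
\newcommand{\Ah}{A_{0,h}}
\newcommand{\Op}{\operatorname{Op}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\title{\textbf{Reconstructing waves on a grid: uniform observability under the geometric control condition}}
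\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
By the theorem of Bardos, Lebeau and Rauch, the geometric control condition implies the exact observability of the wave equation. We prove the discrete version of this theorem. In any smooth bounded domain, finite difference approximations, and finite element approximations on meshes which are uniform away from the boundary, are observable uniformly in the mesh size $h$ up to frequencies of the optimal order $1/h$, in any time larger than the geometric control time. Variable coefficients, staircase boundaries, boundary observation and time discretization are covered. We deduce that, with a vanishing numerical viscosity, the semi-discrete back and forth observer algorithm converges at a rate independent of $h$ and needs no stopping rule, for distributed as well as boundary measurements.

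\medskip
\noindent{\bf Keywords:} Observability -- Geometric control -- Observers -- Finite differences and finite elements -- Semiclassical measures -- Wave equation

\medskip
\noindent{\bf Mathematics Subject Classification:} Primary 93B07. Secondary 35L05, 35A27, 65M06, 65M32, 65M60.
\end{abstract}

\section{Introduction}

This work shows that the usual grid approximations of the wave equation inherit its observability, in a general domain and under the sharp geometric condition, and applies this fact to the reconstruction of initial data.

Consider a conservative system $\dot z=Az$ whose output $y=Cz$ is measured on $[0,\tau]$. Ramdani, Tucsnak and Weiss \cite{RTW} recover $z_0=z(0)$ by running observers forward and backward in time. If $\T^\pm$ are the semigroups generated by $\pm A-C^*C$ and $z^-(0)$ is the result of one round trip, then
\begin{equation}\label{series}
z_0=\sum_{n\ge0}\Lb_\tau^n z^-(0),\qquad \Lb_\tau=\T^-_\tau\T^+_\tau ,
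\end{equation}
and exact observability gives $\|\Lb_\tau\|<1$. Haine and Ramdani \cite{HR} estimated the error made by discretizing \eqref{series}. Their analysis needs $C$ to be bounded, which excludes boundary measurements. Their bound also grows with the number of terms, so that the series is stopped after about $|\ln h|$ of them. To go further one would like the discrete system itself to be observable, uniformly in $h$.

It has been known since Glowinski, Li and Lions \cite{GLL} that this is false, because of slow waves at the scale of the mesh. The natural question is then the following.
\begin{quote}
\emph{Assume the geometric control condition of Bardos, Lebeau and Rauch \cite{BLR}. Is there $\gamma>0$ such that the discrete waves with frequencies below $\gamma/h$ are uniformly observable?}
\end{quote}
Infante and Zuazua \cite{IZ} proved such an inequality in an interval, and Zuazua \cite{Z99} in a square. Discrete multipliers also give uniform stabilization by numerical viscosity for suitable damping regions, see T\'ebou and Zuazua \cite{TZ} and, for plane domains, M\"unch and Pazoto \cite{MP}. In the absence of a boundary, we mention Maci\`a \cite{Mac}, who introduced discrete Wigner measures for this problem on the torus, and the recent work of Li and Wang \cite{LW} in the whole space. Ervedoza \cite{Erv} and Miller \cite{Mil} allow general geometries and unstructured meshes, but only reach frequencies $h^{-\sigma}$ with $\sigma<1$. Other methods avoid the question by relying on the continuous inequality, as in C\^{\i}ndea, Micu and Tucsnak \cite{CMT} or Burman, Feizmohammadi, M\"unch and Oksanen \cite{BFMO}. To our knowledge the question has remained open in general domains; we refer to the surveys of Zuazua \cite{Z05} and of Ervedoza and Zuazua \cite{EZ12}.

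We answer it positively, for schemes which are consistent on a lattice inside the domain and are only required to be symmetric, local and stable near the boundary. For distributed and for boundary observation, we prove
\begin{itemize}
\item uniform observability up to frequency $\gamma/h$, in any time larger than the geometric control time (Theorem \ref{thA});
\item the same result after time discretization, for instance by the leapfrog scheme (Theorem \ref{thB});
\item a contraction factor independent of $h$ for the viscous semi-discrete observers, and an error bound valid for any number of iterations (Theorem \ref{thC}).
\end{itemize}
The constant $\gamma$ comes from a compactness argument and is not explicit. We make no claim about meshes which are unstructured throughout the domain.

There are two difficulties. At frequency $\lambda=\gamma/h$, the phase error of a second order scheme is of order $\gamma^2\lambda\to\infty$, so that discrete waves are not close to continuous ones. Moreover the discrete boundary is rough, so that one has neither a Rellich identity with a sign nor a reflection law. We first use a multiplier of Morawetz type \cite{Mor} which \emph{vanishes} near the boundary, and therefore does not see it. It bounds the discrete normal derivative, as well as the wave at distance one wavelength from the boundary. The second bound allows us to identify the profile of the wave there, and to show that semiclassical measures of discrete waves solve the equation found by G\'erard and Leichtnam \cite{GL} for continuous ones. We conclude by contradiction, in the manner of Lebeau \cite{Leb} and of Burq and G\'erard \cite{BG}.

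In what follows $h$ is small, and $M$ stands for various positive constants which depend only on the continuous problem, on $\tau$ and on the data in assumptions (H1)--(H3) below. Inner products are linear in the first variable, and $\langle s\rangle=(1+s^2)^{1/2}$.

Section \ref{S2} describes the equation and the schemes. Sections \ref{S3} and \ref{S4} deal with the semi-discrete and the fully discrete systems, and Section \ref{S5} with the observers. Three technical lemmas are proved in the Appendix.

\section{The wave equation and its approximations}\label{S2}

\subsection{The continuous system}

Let $\Omega\subset\R^d$, $d\ge2$, be a bounded connected open set with $C^\infty$ boundary. Let the function $\rho$ and the symmetric matrix $a$ be smooth and uniformly positive on $\R^d$, and bounded with all their derivatives. We set $A_0=-\rho^{-1}\operatorname{div}(a\nabla\cdot)$ and consider
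\begin{equation}\label{wave}
\ddot w+A_0w=0\ \text{ in }\R\times\Omega,\qquad w=0\ \text{ on }\R\times\partial\Omega,
\end{equation}
with state $z=(w,\dot w)\in H^1_0(\Omega)\times L^2(\Omega)$. In the \emph{distributed case}, $\cO$ is an open subset of $\Omega$ and $y=\dot w|_\cO$. In the \emph{boundary case}, $\cO$ is an open subset of $\partial\Omega$ and $y=\partial_nw|_\cO$ is the outer conormal derivative.

Let $p(x,\xi)=a(x)\xi\cdot\xi/\rho(x)$. On $\R\times T^*\R^d$, the Hamiltonian field of the wave operator at time frequency $1$ is
$$\cH=-2\partial_t+\{p,\cdot\},\qquad \{p,b\}=\nabla_\xi p\cdot\nabla_xb-\nabla_xp\cdot\nabla_\xi b .$$
We call \emph{rays} its maximal generalized bicharacteristics in $\{x\in\overline\Omega,\ p=1\}$, see \cite{BLR,BDL2}. A point above $\partial\Omega$ is \emph{nondiffractive} if the integral curve of $\cH$ through it lies outside $\overline\Omega$ for all small positive times or for all small negative times. The geometric control condition is:

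\medskip
\noindent{\bf (GCC)} There is $\tau_0<\tau$ such that every ray passes through a point above $(0,\tau_0)\times\cO$, this point being nondiffractive in the boundary case.
\medskip

Near $\partial\Omega$ we use normal geodesic coordinates $(x',x_d)$, in which $\Omega=\{x_d>0\}$ and $p=\xi_d^2+p'(x,\xi')$. We rely on two known results.

\medskip
\noindent{\bf (F1)} (Bardos, Lebeau and Rauch \cite{BLR}; Burq, Dehman and Le Rousseau \cite{BDL1}.) Under (GCC), a finite energy solution of \eqref{wave} whose output vanishes on $(0,\tau)$ is zero.

\medskip
\noindent{\bf (F2)} (The main theorem of Burq, Dehman and Le Rousseau \cite{BDL2}.) Let $\mu\ge0$ be a Radon measure on $\R\times T^*\R^d$ supported in $\{x\in\overline\Omega,\ p=1\}$, and let $\nu\ge0$ be a Radon measure on $\R\times T^*\partial\Omega$ supported in $\{p'\le1\}$. Set $\varrho=(1-p')^{1/2}$ and assume that for all $b\in C_c^\infty$
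\begin{equation}\label{GLeq}
\int\cH b\,d\mu=-\int\frac{b(t,x',0,\xi',\varrho)-b(t,x',0,\xi',-\varrho)}{2\varrho}\,d\nu ,
\end{equation}
the quotient being $\partial_{\xi_d}b$ when $\varrho=0$. Then the support of $\mu$ is a union of rays.

\subsection{The schemes}

Let $r\in C^\infty(\R^d)$ be positive in $\Omega$, negative outside $\overline\Omega$, constant outside a compact set, and equal to the signed distance to $\partial\Omega$ near $\partial\Omega$. Let $\pi$ be the nearest point projection on $\partial\Omega$. Fix $R\ge\sqrt d$ and set $S=\{\alpha\in\Z^d:0<|\alpha|\le R\}$.

A scheme consists of two disjoint finite subsets of $\R^d$, the free nodes $\Omega_h$ and the Dirichlet nodes $\Gamma_h$, and of real symmetric weights $k_{xy}$, $m_{xy}$. For functions on the nodes we set
\begin{align*}
k_h(u,v)&=\frac{h^{d-2}}2\sum_{x,y\in\Omega_h\cup\Gamma_h}k_{xy}\,(u(x)-u(y))\,\overline{(v(x)-v(y))},\\
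m_h(u,v)&=h^d\sum_{x,y\in\Omega_h}m_{xy}\,u(x)\overline{v(y)} .
\end{align*}
Let $H_h$ be the space of functions which vanish on $\Gamma_h$. We write $\|u\|_h^2=h^d\sum_x|u(x)|^2$, and $\|u\|_{h,E}$ when the sum is restricted to the nodes in $E$. The size $Du\ge0$ of the discrete gradient is defined by
$$Du(x)^2=h^{-2}\sum_{|y-x|\le Rh}|u(x)-u(y)|^2+h^{-2}\,\mathbf 1_{\{r(x)\le2Rh\}}\,|u(x)|^2 .$$
We always make the following assumptions, uniformly in $h$.
\begin{itemize}
\item[(H1)] \emph{Locality.} Distinct nodes are at distance at least $h/M$. One has $r\ge-Rh$ at all nodes and $r\le Rh$ on $\Gamma_h$. In $\{r>Rh\}$ the nodes are exactly the points of $h\Z^d$. The weights are bounded, and vanish for $|x-y|>Rh$.
\item[(H2)] \emph{Stability.} $\|u\|_h^2\le Mm_h(u,u)$ and $\|Du\|_h^2\le Mk_h(u,u)$ for $u\in H_h$.
\item[(H3)] \emph{Interior consistency.} There are smooth real functions $\kappa_\alpha=\kappa_{-\alpha}$ and $m_\alpha=m_{-\alpha}$, $\alpha\in S$, bounded with all their derivatives, such that $\frac12\sum_\alpha\kappa_\alpha\,\alpha\otimes\alpha=a$ and, at the nodes with $r(x)>2Rh$,
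$$k_{x,x+h\alpha}=\kappa_\alpha(x)+O(h),\quad m_{x,x+h\alpha}=m_\alpha(x)+O(h),\quad \sum_ym_{xy}=\rho(x)+O(h).$$
\end{itemize}

\begin{remark}
The two basic examples are the following.

1. \emph{Finite differences with a staircase boundary}, for $a=I$. Here $\Omega_h=\Omega\cap h\Z^d$, the set $\Gamma_h$ consists of the exterior lattice neighbours of $\Omega_h$, $k_{xy}=\mathbf 1_{\{|x-y|=h\}}$ and $m_{xy}=\rho(x)\mathbf 1_{\{x=y\}}$. To check (H2), extend $u$ by zero and note that a node with $r\le2Rh$ is a bounded number of lattice steps away from the exterior.

2. \emph{$P_1$ finite elements}, with exact or lumped mass, on a quasi-uniform mesh whose boundary lies within $O(h)$ of $\partial\Omega$ and which, outside a layer of width $O(h)$, is a fixed translation invariant triangulation of $\Z^d$ scaled by $h$. Here $k_h$ and $m_h$ are the stiffness and mass forms. Assumption (H2) follows from the Poincar\'e inequality on balls of radius $Mh$ for the extension by zero, and (H3) holds because affine functions are reproduced exactly.
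\end{remark}

Define $\Ah$ on $H_h$ by $m_h(\Ah u,v)=k_h(u,v)$. The semi-discrete wave equation $\ddot u+\Ah u=0$ reads $\dot z=A_hz$ in $X_h=H_h\times H_h$, where
$$A_h=\begin{pmatrix}0&I\\-\Ah&0\end{pmatrix}=i\Lambda_h,\qquad \|(u_1,u_2)\|^2=k_h(u_1,u_1)+m_h(u_2,u_2).$$
The operator $\Lambda_h$ is self-adjoint, and $1/M\le|\Lambda_h|\le M/h$ by Lemma \ref{lemA1}. The \emph{frequencies} of $z$ are the eigenvalues of $\Lambda_h$ present in its expansion. We denote by $X_h(\lambda)$ the space of states with frequencies in $[-\lambda,\lambda]$, and by $\Pi_\lambda$ the orthogonal projector on it.

The discrete conormal derivative of $u\in H_h$ is
$$\partial_hu(x)=-h^{-1}\sum_yk_{xy}u(y),\qquad x\in\Gamma_h .$$
With $\langle f,g\rangle_\Gamma=h^{d-1}\sum_{\Gamma_h}f\bar g$, it satisfies Green's formula: for any function $v$ on the nodes,
\begin{equation}\label{green}
k_h(u,v)=m_h(\Ah u,v)+\langle\partial_hu,v\rangle_\Gamma .
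\end{equation}
In the distributed case, $C_h(u_1,u_2)$ is the restriction of $u_2$ to $\Omega_h\cap\cO$, with the norm $\|\cdot\|_h$. In the boundary case, it is the restriction of $\partial_hu_1$ to $\Gamma_h\cap\pi^{-1}(\cO)$, with the norm $\|\cdot\|_\Gamma$. Let $\Sigma_h=\{|r|<4Rh\}$. By (H1) and Lemma \ref{lemA1},
\begin{equation}\label{crude}
\|\partial_hu\|_\Gamma\le Mh^{-3/2}\|u\|_{h,\Sigma_h}\le Mh^{-1/2}\|Du\|_h,\qquad\text{so that}\quad\|C_h\|\le Mh^{-1/2}.
\end{equation}

\section{Space Semi-Discretization}\label{S3}

\subsection{Statement of the main result}

\begin{theorem}\label{thA}
Assume {\rm(GCC)} and {\rm(H1)--(H3)}. In both the distributed and the boundary case, there exist $\gamma,h^*,M>0$ such that for all $h\in(0,h^*)$
\begin{equation}\label{obs}
\frac1M\|z\|^2\le\int_0^\tau\|C_he^{tA_h}z\|^2dt\le M\|z\|^2,\qquad\forall z\in X_h(\gamma/h).
\end{equation}
Moreover, without any filtering of the data,
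\begin{equation}\label{obs2}
\|\Pi_{\gamma/h}z\|^2\le M\int_0^\tau\|C_he^{tA_h}z\|^2dt+Mh\|z\|^2,\qquad\forall z\in X_h .
\end{equation}
\end{theorem}

By duality, the component in $X_h(\gamma/h)$ of any state of $\dot z=A_hz+C_h^*f$ can be driven to zero in time $\tau$, at a cost independent of $h$.

\begin{remark}
The geometry and the time are those which are sharp for the continuous equation \cite{BG}. The order $1/h$ is that of the whole spectrum, and the filter cannot be removed. Indeed, for finite differences with $\rho=1$, let $u(x)=(-1)^{(x_1+\dots+x_d)/h}\phi(x)$ with $0\ne\phi\in C_c^\infty(\Omega\setminus\overline\cO)$. Then $(\Ah-4dh^{-2})u=O(1)$, hence $(\Ah^{1/2}-2\sqrt d/h)u=O(h)$. The solution issued from $(0,u)$ thus stays within $O(h)$ of states supported in $\operatorname{supp}\phi$, and its output tends to zero by \eqref{crude}.
\end{remark}

\subsection{Proof of Theorem \ref{thA}}

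We shall work in $L^2(\R^d)$, with inner product $\langle\cdot,\cdot\rangle$ and norm $\|\cdot\|$. Let $Q_x=x+h[-\frac12,\frac12)^d$. For $u\in H_h$ and $\Psi\in L^2(\R^d)$, set
$$\tilde u=\sum_{r(x)>Rh}u(x)\mathbf 1_{Q_x},\qquad\Psi_h(x)=h^{-d}\int_{Q_x}\Psi\quad(x\in\Omega_h\cup\Gamma_h).$$
Note that $\tilde u$ is supported in $\Omega$. For $e\in\Z^d$, let
$$\delta_ef=\frac{f(\cdot+he/2)-f(\cdot-he/2)}h,\qquad\sigma_ef=\frac{f(\cdot+he/2)+f(\cdot-he/2)}2 .$$
Then $\delta_e^*=-\delta_e$, $\sigma_e^*=\sigma_e$ and $\delta_e(fg)=\delta_ef\,\sigma_eg+\sigma_ef\,\delta_eg$. Lemma \ref{lemA2} compares $k_h$ and $m_h$ with the self-adjoint operators
$$\cK=-\frac12\sum_{\alpha\in S}\delta_\alpha\kappa_\alpha\delta_\alpha,\qquad\cM=\rho+\frac{h^2}2\sum_{\alpha\in S}\delta_\alpha m_\alpha\delta_\alpha .$$

\subsubsection{An estimate near the boundary}

For $0<L\le1$ we introduce, on $\{r\ge-L/2\}$, the weight
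$$\theta=\theta_L=L^{1/2}(L+r)^{-2}.$$
The next result does not use (GCC).

\begin{proposition}\label{layer}
There exist $\gamma_0,M>0$ with the following property. Let $h/\gamma_0\le L\le1$, $0\le\lambda\le1/L$, and let $u,f,f'\in H_h$ satisfy $(\Ah-\lambda^2)u=f+f'$. Then
$$\|\theta u\|_h^2\le M\cE,\qquad\cE:=\|Du\|_h^2+\lambda^2\|u\|_h^2+\|f\|_h^2+L^{-2}\|\theta^{-1}f'\|_h^2 .$$
\end{proposition}

\begin{proof}
Set $v=\tilde u$, $I=\|\theta u\|_h^2$ and $J=L^2\|\theta Du\|_h^2$. For small $\gamma_0$, translations of size $O(h)$ change $L+r$ by bounded factors. We use this without comment.

\emph{Step 1: an energy estimate.} We test the equation with $L^2\theta^2u$ and use \eqref{ims}. Since $L^2\theta^2\le M/(h+|r|)$, the term containing $f$ is at most $M\|f\|_h\|Du\|_h$ by \eqref{hardy}. Since $L^2\theta^2\le M/L$, the term containing $f'$ is at most $M(\cE I)^{1/2}$. As $\lambda L\le1$, we get
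\begin{equation}\label{cacc}
J\le M(I+\cE).
\end{equation}

Let $s_0\in(0,1)$ be a parameter to be fixed, and assume $5R\gamma_0\le s_0$. In this proof $M_0$ and the $O(\cdot)$ terms may depend on $s_0$, while $M$ does not. None of them depends on $\gamma_0$. We call \emph{negligible} a quantity bounded by $M_0(\cE+(\cE I)^{1/2}+\gamma_0I)$, and write $\approx$ for equality up to such a quantity. Let $\omega=(L+r)^{-2}+\gamma_0\theta^2$. By Lemma \ref{lemA1} and \eqref{cacc}, for $|e|\le2R$,
\begin{equation}\label{negl}
\int|\delta_ev|^2,\qquad\int\omega|v|^2,\qquad h^2\int\theta^2|\delta_ev|^2\qquad\text{are negligible.}
\end{equation}
We shall use the correlations
$$c_e=\Re\big(v(\cdot+he/2)\,\overline{v(\cdot-he/2)}\big)=\sigma_e|v|^2-\tfrac{h^2}2|\delta_ev|^2 .$$
The second expression and \eqref{negl} show that
\begin{equation}\label{rule}
\int\big(H+O(\omega)\big)c_e\approx\int H|v|^2\qquad\text{whenever }|H|+L|\nabla H|\le M_0\theta^2 .
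\end{equation}

\emph{Step 2: the multiplier.} Let $\chi_0$ be a smooth nondecreasing function, equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. Define the following functions of $r$:
$$\psi=\chi_0\Big(\frac r{s_0L}\Big)\frac{Lr}{(L+r)^3},\qquad\varphi=\int_0^r\psi,\qquad\zeta=\frac\psi{L+r},\qquad G=-\zeta'-\frac\psi{(L+r)^2}-\frac{\psi''}4 .$$
We have $0\le\varphi\le1$ and $|\psi^{(j)}|\le M_0L(L+r)^{-2-j}$ for $j\le3$. For $r\ge2s_0L$, with $\ell=L+r$, one has $\psi=L\ell^{-2}-L^2\ell^{-3}$, so that
$$G=(3-1-\tfrac32)L\ell^{-4}+(-4+1+3)L^2\ell^{-5}.$$
Differentiating the cutoff in the remaining region, we obtain
\begin{equation}\label{G}
G=\tfrac12\theta^2\ \text{ for }r\ge2s_0L,\qquad|G|\le Ms_0^{-1}L^{-3}\ \text{ for }r\le2s_0L .
\end{equation}

Write $\cK-\lambda^2\cM=P-\lambda^2\rho$, where $P=-\sum_\alpha\delta_\alpha a_\alpha\delta_\alpha$ and $a_\alpha=\frac12(\kappa_\alpha+\lambda^2h^2m_\alpha)$. Set
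$$n_\alpha=a_\alpha\,\alpha\cdot\nabla r,\qquad n=\sum_\alpha n_\alpha\,\alpha\cdot\nabla r,\qquad q_\alpha=n_\alpha\varphi(r).$$
Since $|n-a\nabla r\cdot\nabla r|\le M\gamma_0^2$, we have $n\ge1/M$ in a fixed neighbourhood of $\partial\Omega$. Our multiplier is the skew-adjoint operator
$$\cX v(x)=\frac1h\sum_{\beta\in S}\Big[q_\beta\big(x+\tfrac{h\beta}2\big)v(x+h\beta)-q_\beta\big(x-\tfrac{h\beta}2\big)v(x-h\beta)\Big].$$
As $|q_\beta|\le M$ and $|\nabla q_\beta|\le M_0/(L+r)$, Lemma \ref{lemA1} gives
$$\|\cX v\|\le M_0\|Du\|_h,\qquad\|\theta\cX v\|\le M_0L^{-1}(I+J)^{1/2}.$$
Moreover $\cX v=0$ on $\Sigma_h$, because $s_0L\ge5Rh$. We may therefore test the equation with $(\cX v)_h\in H_h$. Lemma \ref{lemA2}, in which the boundary terms vanish and $h\|\delta_\alpha\Psi\|\le2\|\Psi\|$, yields $\langle(P-\lambda^2\rho)v,\cX v\rangle\approx0$. The commutator $[\rho,\cX]$ is bounded, so that $\lambda^2\Re\langle\rho v,\cX v\rangle\approx0$. Hence
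\begin{equation}\label{mor0}
\Re\langle Pv,\cX v\rangle\approx0 .
\end{equation}

\emph{Step 3: computation of the commutator.} Writing $g^\pm=g(\cdot\pm h\beta/2)$, we have
$$\Re\langle Pv,\cX v\rangle=\frac1h\sum_{\alpha,\beta}\Re\int\Big[a_\alpha^-\,\delta_\alpha v^-\,\overline{\delta_\alpha(q_\beta v^+)}-a_\alpha^+\,\delta_\alpha v^+\,\overline{\delta_\alpha(q_\beta v^-)}\Big].$$
We expand by the Leibniz rule. The terms containing $\sigma_\alpha q_\beta$ add up to $h^{-1}(a_\alpha^--a_\alpha^+)\,\sigma_\alpha q_\beta\,\Re(\delta_\alpha v^-\overline{\delta_\alpha v^+})$, whose integral is negligible. In the terms containing $\delta_\alpha q_\beta=O((L+r)^{-1})$, we may replace $a_\alpha^\pm$ by $a_\alpha$, again by \eqref{negl}. Multiplying out gives
$$\Re\big(\delta_\alpha v^-\,\overline{\sigma_\alpha v^+}-\delta_\alpha v^+\,\overline{\sigma_\alpha v^-}\big)=h^{-1}(c_{\alpha-\beta}-c_{\alpha+\beta}).$$
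With $F_{\alpha\beta}=a_\alpha\delta_\alpha q_\beta$, we have thus obtained
\begin{equation}\label{mor1}
\Re\langle Pv,\cX v\rangle\approx\sum_{\alpha,\beta}h^{-2}\int F_{\alpha\beta}\,(c_{\alpha-\beta}-c_{\alpha+\beta}).
\end{equation}
The centred differences $d_\alpha=\delta_\alpha\sigma_\alpha$ satisfy
$$2\Re(d_\alpha v\,\overline{d_\beta v})=h^{-2}(\sigma_{\alpha+\beta}c_{\alpha-\beta}-\sigma_{\alpha-\beta}c_{\alpha+\beta}).$$
With $F=F_{\alpha\beta}$, the general term of \eqref{mor1} is therefore equal to
$$2\int F\,\Re(d_\alpha v\,\overline{d_\beta v})-\int\frac{\sigma_{\alpha+\beta}F-F}{h^2}\,c_{\alpha-\beta}+\int\frac{\sigma_{\alpha-\beta}F-F}{h^2}\,c_{\alpha+\beta}.$$
Now $1+|\psi|+|\psi'|+h|\psi'''|=O(\omega)$ and $\psi''=O(\theta^2)$. Taylor's formula then gives
$$F=n_\alpha n_\beta\psi+O(1+h^2\theta^2),\qquad\frac{\sigma_eF-F}{h^2}=\frac18(e\cdot\nabla r)^2n_\alpha n_\beta\psi''+O(\omega).$$
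We use \eqref{negl} and \eqref{rule}, and sum over $\alpha$ and $\beta$. With $Tv=\sum_\alpha n_\alpha d_\alpha v$, relations \eqref{mor0} and \eqref{mor1} become
\begin{equation}\label{mor2}
\int\psi|Tv|^2-\frac14\int n^2\psi''|v|^2\approx0 .
\end{equation}

\emph{Step 4: a Hardy inequality.} Expanding $\psi\,|Tv-nv/(L+r)|^2\ge0$ gives
$$\psi|Tv|^2\ge2n\zeta\,\Re(Tv\,\bar v)-n^2\psi(L+r)^{-2}|v|^2 .$$
We have $2\Re(d_\alpha v\,\bar v)=\delta_\alpha c_\alpha$ and $\delta_\alpha(nn_\alpha\zeta)=nn_\alpha(\alpha\cdot\nabla r)\zeta'+O(\omega)$. By \eqref{rule},
$$2\int n\zeta\,\Re(Tv\,\bar v)\approx-\int n^2\zeta'|v|^2 .$$
Together with \eqref{mor2}, this shows that $\int n^2G|v|^2$ is bounded above by a negligible quantity. Recall \eqref{G}, that $n\ge1/M$ near $\partial\Omega$, and that $\theta\le M$ away from $\partial\Omega$. It follows that
$$I\le Ms_0^{-1}L^{-3}\|u\|^2_{h,\{r\le3s_0L\}}+M_0\big(\cE+(\cE I)^{1/2}+\gamma_0I\big).$$
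By \eqref{hardy} and \eqref{cacc}, the first term on the right is at most $Ms_0J\le Ms_0(I+\cE)$. We choose $s_0$ small, then $\gamma_0$ small, and the result follows.
\end{proof}

Suppose that $z=(u_1,u_2)$ has its frequencies in $[j,j+1)$, where $j\in\Z$. For $u=u_1$, $\lambda=|j|$ and $f'=0$, the spectral theorem gives $\cE\le M\|z\|^2$. Thus
\begin{equation}\label{packet}
\|\theta_Lu_1\|_h\le M\|z\|\qquad\text{if }h/\gamma_0\le L\le1\text{ and }|j|\le1/L .
\end{equation}
Taking $L=h/\gamma_0$ and using \eqref{crude}, we find
\begin{equation}\label{hidden}
\|\partial_hu_1\|_\Gamma+h^{-3/2}\|u_1\|_{h,\Sigma_h}\le M\|z\|\qquad\text{if }|j|\le\gamma_0/h .
\end{equation}
Hence Lemma \ref{lemA3} applies to $C_h$ on $X_h(\gamma_0/2h)$. This proves the upper bound in \eqref{obs}.

\subsubsection{Propagation and reflection of discrete waves}

Fix $\chi\in C^\infty(\R)$ with $0<\chi\le1$ on $(0,\tau)$ and $\chi=0$ elsewhere, and set
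$$\mathcal Q_h(z)=\int\chi(t)^2\|C_he^{tA_h}z\|^2dt .$$

\begin{proposition}\label{high}
Assume {\rm(GCC)}. Consider a sequence of triples $(h,\ep,z)$ with $\ep\to0$, $h/\ep\to0$, $z\in X_h$ and $\|z\|=1$. Assume that the frequencies of $z$ lie in $\ep^{-1}[1-o(1),1+o(1)]$, or else in the opposite interval. Then $\liminf\mathcal Q_h(z)>0$.
\end{proposition}

\begin{proof}
We extract subsequences freely, and suppose that $\mathcal Q_h(z)\to0$. By complex conjugation we may assume that the frequencies are positive. For functions of time, $O(\cdot)$ and $o(\cdot)$ are understood in $L^2_{\rm loc}(\R)$, or in $L^1_{\rm loc}(\R)$ for sesquilinear expressions. We use the standard semiclassical calculus with parameter $\ep$, and its Sobolev spaces $H^k_\ep$ (see Zworski \cite[Chapters 4, 5 and 9]{Zw}).

\emph{Step 1: the equation in the whole space.} Let $(u,\dot u)=\ep^{-1}e^{tA_h}z$, $v=\tilde u$ and $\|v\|_*=\ep^{-1/2}\|\langle r/\ep\rangle^{-2}v\|$. By \eqref{packet} with $L=\ep/2$, by \eqref{hidden} and by Lemma \ref{lemA3},
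\begin{equation}\label{bounds}
\|u\|_h+\ep\|Du\|_h+\|v\|_*+\ep h^{-3/2}\|u\|_{h,\Sigma_h}=O(1).
\end{equation}
The functions $\ep\dot u-iu$ and $\ep^2\ddot u+u$ are solutions with the same frequencies as $u$, and with amplitudes multiplied by $o(1)$. For them the left-hand side of \eqref{bounds} is therefore $o(1)$. Set
$$g=\ep h^{-1}\sum_{x\in\Gamma_h}\partial_hu(x)\mathbf 1_{Q_x}.$$
This function is supported in $\Sigma_h$, and $h^{1/2}\|g\|=O(1)$ by \eqref{crude}. Formula \eqref{green} reads $\ep m_h(\ddot u,\Psi_h)+\ep k_h(u,\Psi_h)=\langle g,\Psi\rangle$. Call $\Psi(t)$ \emph{admissible} if
$$\|\Psi\|_{H^1_\ep(\R^d)}+h^{-1/2}\|\Psi\|_{H^1_\ep(\Sigma_h)}=O(1).$$
For such $\Psi$, by \eqref{bounds}, the four error terms of Lemma \ref{lemA2} are, after multiplication by $\ep$, of orders $h/\ep$, $h/\ep$, $h/\ep$ and $(h/\ep)^2$. Hence
\begin{equation}\label{master}
\ep\langle\cM\ddot v+\cK v,\Psi\rangle=\langle g,\Psi\rangle+o(1).
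\end{equation}

\emph{Step 2: traces.} Let $b\in C_c^\infty(\R\times T^*\R^d)$ be real, and let $B(t)$ be its Weyl quantization. If $b$ vanishes near $\partial\Omega$, then $Bv=O(\ep^\infty)$ in every $C^k$ near $\partial\Omega$. In this case $Bv$ is admissible and $\langle Bv,g\rangle=o(1)$.

Now take a normal geodesic chart, with $dx=j\,dx'dx_d$, and write $\Psi^\flat$ for $(\rho j)^{1/2}\Psi$ read in this chart. Let $\vartheta$ be a cutoff supported in the chart, equal to $1$ on a smaller open set $\mathcal W$. Define
$$U(t,x',s)=(\vartheta v)^\flat(t,x',\ep s),\qquad\phi(t,x')=\int(\vartheta g/\rho)^\flat\,dx_d .$$
By Step 1, $\langle s\rangle^{-2}U$ and $\phi$ are $O(1)$ in $L^2$, and $U=0$ for $s<0$. Let $\Op'$ be the left quantization in $x'$. If $b$ is supported above $\mathcal W$, the invariance of the principal symbol gives
$$(\vartheta Bv)^\flat(\cdot,x_d)=\int\Op'\big(\beta(x_d,s-x_d/\ep)\big)U(s)\,ds+O(\ep),\qquad\beta(x_d,s)=\frac1{2\pi}\int e^{-is\xi_d}b\,d\xi_d .$$
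The remainder is $O(\ep)$ in every $H^k_\ep$, so that its traces on the hyperplanes $x_d=\text{const}$ are $O(\ep^{1/2})$. The symbol $\beta$ is a Schwartz function of $s$. Consequently the traces of $(\ep\nabla)^kBv$ on these hyperplanes are $O(1)$ in $L^2$, uniformly for $|x_d|\le\ep$. So $Bv$ is admissible. On the support of $g$ we may replace it by its trace on $x_d=0$, with an error $O(h/\ep)$. Thus
\begin{equation}\label{trace}
\langle Bv,g\rangle=\int\big\langle\Op'(\beta(0,s))U(s),\phi\big\rangle\,ds+o(1)=O(1).
\end{equation}
By a partition of unity, $Bv$ is admissible and $\langle Bv,g\rangle=O(1)$ for every $b$.

\emph{Step 3: the interior measure.} Define the measure $\mu\ge0$ by $\int\langle Bv,\rho v\rangle dt\to\int b\,d\mu$. It is supported above $\overline\Omega$. Lemma \ref{lemA1} gives $\|v\|\ge1/M$ and $\|v(\cdot+e)-v\|\le M(|e|+h)/\ep$. No mass escapes to $|\xi|=\infty$, and so $\mu\ne0$.

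The symbol of $\ep\delta_\alpha$ is $2i\frac\ep h\sin(\frac h{2\ep}\alpha\cdot\xi)$. It is bounded in the class $S(\langle\xi\rangle)$ and tends to $i\alpha\cdot\xi$ in $C^\infty_{\rm loc}$. The symbols of $\ep^2\cK$ and $\cM$ are thus bounded in $S(\langle\xi\rangle^2)$, and tend to $\rho p$ and $\rho$ in $C^\infty_{\rm loc}$. Multiplying \eqref{master} by $\ep$, with $\Psi=Bv$, we get $\int(p-1)b\,d\mu=0$. So $p=1$ on the support of $\mu$. We also have, in operator norm,
$$\frac i\ep[\ep^2\cK,B]=\Op\{\rho p,b\}+o(1),\qquad\frac i\ep[\cM,B]=\Op\{\rho,b\}+o(1).$$
No rate of convergence of the symbols is needed here, which is why the large phase error is harmless. An integration by parts in time gives
$$\int\ep\langle\cM\ddot v+\cK v,Bv\rangle dt=\int\ep\big(-\langle\cM\dot v,\dot Bv\rangle-\langle\cM\dot v,B\dot v\rangle+\langle\cK v,Bv\rangle\big)dt .$$
Since $\ep\dot v=iv+o(1)$, the imaginary part of the right-hand side tends to
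$$\int\Big(-\partial_tb+\frac{\{\rho p-\rho,b\}}{2\rho}\Big)d\mu=\frac12\int\cH b\,d\mu .$$
By \eqref{master}, we obtain
\begin{equation}\label{transport}
\int\cH b\,d\mu=-2\lim\Im\int\langle Bv,g\rangle\,dt .
\end{equation}

\emph{Step 4: the profile at the boundary.} We return to the chart, and define $\nu\ge0$ above $\mathcal W$ by $\int\langle\Op'(e)\phi,\phi\rangle dt\to\int e\,d\nu$. Let $e(t,x',\xi',s)$ be smooth and compactly supported above $\mathcal W$. By a diagonal extraction, the limit
$$\ell(e)=\lim\iint\big\langle U(s),\Op'(e(s))\phi\big\rangle\,ds\,dt$$
exists for all such $e$. The Cauchy--Schwarz inequality gives $|\ell(e)|\le M\|\langle s\rangle^2e\|_{L^2(\nu\otimes ds)}$, locally in time. Hence
$$\ell(e)=\iint\cU\,\bar e\,ds\,d\nu,$$
where $\langle s\rangle^{-2}\cU\in L^2(\nu\otimes ds)$ locally in time, and $\cU=0$ for $s<0$.

We apply \eqref{master} to the function defined by $\Psi^\flat(\cdot,x_d)=\Op'(e(x_d/\ep))\phi$. It is supported in $\{|r|\le M\ep\}$, and the traces of $(\ep\nabla)^k\Psi$ are $O(1)$. So $\Psi$ is admissible, and it is $O(\ep^{1/2})$ in every $H^k_\ep$. For any $\Psi'$ with such a support, $|\langle v,\Psi'\rangle|\le M\ep^{1/2}\|v\|_*\|\Psi'\|$. Since $\|\ep^2\ddot v+v\|_*=o(1)$, the left-hand side of \eqref{master} equals $\ep^{-1}\langle v,(\ep^2\cK-\cM)\Psi\rangle+o(1)$. By Taylor's formula and the tangential calculus, we have in $L^2$
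\begin{align*}
(\ep^2\cK-\cM)\Psi&=\rho(\ep^2A_0-1)\Psi+o(\ep^{1/2}),\\
\big((\ep^2A_0-1)\Psi\big)^\flat&=\Op'\big((-\partial_s^2+p'-1)e\big)\phi\,\big|_{s=x_d/\ep}+o(\ep^{1/2}).
\end{align*}
Here $p'$ is evaluated at $x_d=0$, and the remainders are supported in $\{|r|\le M\ep\}$. As in Step 2, $\langle g,\Psi\rangle=\langle\phi,\Op'(e(0))\phi\rangle+o(1)$. In the limit,
$$\iint\cU\;\overline{(-\partial_s^2+p'-1)e}\,ds\,d\nu=\int\bar e\,|_{s=0}\,d\nu .$$
Take for $e$ the product of a function of $(t,x',\xi')$ and of a function of $s$ in a countable dense family. We see that $(-\partial_s^2+p'-1)\cU$ is the Dirac mass at $s=0$, for $\nu$-almost every $(t,x',\xi')$. Where $p'>1$, the solution which vanishes for $s<0$ grows exponentially, and this is incompatible with $\langle s\rangle^{-2}\cU\in L^2$. Thus $\nu$ is supported in $\{p'\le1\}$, and
$$\cU=-\mathbf 1_{\{s>0\}}\,\frac{\sin\varrho s}\varrho\qquad(\text{equal to }-s\mathbf 1_{\{s>0\}}\text{ if }\varrho=0).$$

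We can now pass to the limit in \eqref{trace}. Large values of $s$ contribute uniformly little, by the decay of $\beta$ and the weighted bound on $U$. Since $b$ is real, Fourier inversion gives
$$b|_{\xi_d=\varrho}-b|_{\xi_d=-\varrho}=-4\int_0^\infty\Im\beta(0,s)\sin(\varrho s)\,ds\qquad\text{at }x_d=0 .$$
Therefore
$$\lim\Im\int\langle Bv,g\rangle dt=\iint\Im\beta(0,s)\,\cU\,ds\,d\nu=\int\frac{b|_{\xi_d=\varrho}-b|_{\xi_d=-\varrho}}{4\varrho}\,d\nu .$$
With \eqref{transport}, this is \eqref{GLeq} for $b$ supported above $\mathcal W$. Patching the measures $\nu$ of finitely many charts by a partition of unity, we obtain \eqref{GLeq} for all $b$.

\emph{Step 5: conclusion.} By (F2), the support of $\mu$ contains a ray. In the distributed case, $\mathcal Q_h(z)\to0$ and $\ep\dot v=iv+o(1)$ imply that $\mu=0$ above $(0,\tau)\times\cO$. This contradicts (GCC). In the boundary case, $\phi\to0$ in $L^2_{\rm loc}((0,\tau)\times\cO)$, so that $\nu=0$ above this set. By \eqref{GLeq}, $\mu$ is then invariant under the flow of $\cH$ near the nondiffractive point given by (GCC). This point lies in the support of $\mu$, and the flow carries it outside $\overline\Omega$, where $\mu=0$. This is again a contradiction.
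\end{proof}

\subsubsection{End of the proof}

We claim that there is $\gamma\in(0,\gamma_0/4]$ such that, for small $h$,
\begin{equation}\label{claim}
\|z\|^2\le M\mathcal Q_h(z),\qquad\forall z\in X_h(2\gamma/h).
\end{equation}
If not, there is a sequence $(h,\gamma,z)$ with $h\to0$, $\gamma\to0$, $z\in X_h(\gamma/h)$, $\|z\|=1$ and $\mathcal Q_h(z)\to0$.

We first eliminate the bounded frequencies. Let $(u,\dot u)=e^{tA_h}z$. By Lemma \ref{lemA1} and the theorems of Riesz--Kolmogorov and Ascoli, a subsequence of $\tilde u$ converges in $C_{\rm loc}(\R;L^2)$ to some $w\in L^\infty(\R;H^1_0(\Omega))\cap W^{1,\infty}(\R;L^2(\Omega))$. By \eqref{green} and Lemma \ref{lemA2}, for $\Psi\in C_c^\infty(\R\times\R^d)$,
$$\iint\rho\,w\,\overline{(\ddot\Psi+A_0\Psi)}\,dx\,dt=\lim\int\langle\partial_hu,\Psi_h\rangle_\Gamma\,dt .$$
Taking $\Psi$ supported in $\R\times\Omega$, we see that $w$ solves \eqref{wave}. The left-hand side is then equal to $\iint_{\R\times\partial\Omega}\partial_nw\,\overline\Psi$. In both cases the output of $w$ therefore vanishes on $(0,\tau)$, and $w=0$ by (F1). Thus $\|u(t)\|_h\to0$ locally uniformly.

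Given $\lambda>0$, choose $f\in C_c^\infty(\R)$ such that $\check f(s)=\int f(t)e^{its}dt$ has modulus at least $1$ on $[-\lambda,\lambda]$. Both components of $\check f(\Lambda_h)z=(\int fu\,dt,-\int\dot fu\,dt)$ tend to zero in $\|\cdot\|_h$. Hence $\Pi_\lambda z\to0$ in $X_h$. We can thus choose $W\to\infty$ so slowly that $\Pi_{W^2}z\to0$. By the upper bound in \eqref{obs}, we may remove this component, and assume that $\Pi_{W^2}z=0$, $\|z\|\to1$ and $\mathcal Q_h(z)\to0$.

Let $\varpi\in C_c^\infty(-1,1)$ be real with $\sum_{l\in\Z}\varpi(\cdot-l)^2=1$. Set $\varpi_l(\lambda)=\varpi(\lambda/W-l)$ and $z^{(l)}=\varpi_l(\Lambda_h)z$. In the sense of Lemma \ref{lemA3}, the form $\mathcal Q_h$ has the kernel $k_0(\lambda-\lambda')$, where $k_0(s)=\int\chi^2e^{its}dt$. The form $\mathcal Q_h(z)-\sum_l\mathcal Q_h(z^{(l)})$ has the kernel
$$\tfrac12k_0(\lambda-\lambda')\sum_l\big(\varpi_l(\lambda)-\varpi_l(\lambda')\big)^2 ,$$
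to which the lemma applies with $\delta=M/W^2$. So $\sum_l\mathcal Q_h(z^{(l)})\to0$, whereas $\sum_l\|z^{(l)}\|^2\to1$. Along the sequence we can then select $l$ with $z^{(l)}\ne0$ and $\mathcal Q_h(z^{(l)})/\|z^{(l)}\|^2\to0$. Necessarily $|l|\ge W-1$ and $(|l|-1)W\le\gamma/h$. This contradicts Proposition \ref{high} with $\ep=1/(|l|W)$. We have proved \eqref{claim}, and hence \eqref{obs}.

Finally, let $\Theta\in C_c^\infty(-2\gamma,2\gamma)$ be equal to $1$ on $[-\gamma,\gamma]$, and let $\Theta_h=\Theta(-ih\partial_t)$. We apply \eqref{claim} to $\Theta(h\Lambda_h)z$, whose output is $\Theta_h(C_he^{tA_h}z)$. The commutator $[\Theta_h,\chi]$ is $O(h)$ from $L^\infty(\R)$ to $L^2(\R)$. With \eqref{crude}, we obtain
\begin{equation}\label{obs3}
\|\Pi_{\gamma/h}z\|\le M\big\|\Theta_h(\chi\,C_he^{tA_h}z)\big\|_{L^2(\R)}+Mh^{1/2}\|z\|,\qquad\forall z\in X_h ,
\end{equation}
which implies \eqref{obs2}.\qed

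\section{Full Discretization}\label{S4}

\subsection{Statement of the main result}

We consider conservative time schemes of the form
$$z^{k+1}=\exp\big(iF(\Delta t\,\Lambda_h)\big)z^k,$$
where $F$ is real and smooth near $0$, $F(0)=0$ and $F'(0)=1$. The Crank--Nicolson scheme corresponds to $F(s)=2\arctan(s/2)$. For $F(s)=2\arcsin(s/2)$, the first components $u^k$ are the solutions of the leapfrog scheme
$$u^{k+1}-2u^k+u^{k-1}+\Delta t^2\Ah u^k=0 .$$

\begin{theorem}\label{thB}
Under the assumptions of Theorem \ref{thA}, there exist $\gamma,h^*,\Delta t^*,M>0$ such that for all $h\in(0,h^*)$ and all $\Delta t\in(0,\Delta t^*)$
$$\frac1M\|z^0\|^2\le\Delta t\sum_{0\le k\Delta t\le\tau}\|C_hz^k\|^2\le M\|z^0\|^2,\qquad\forall z^0\in X_h\Big(\frac\gamma{h+\Delta t}\Big).$$
\end{theorem}

\begin{remark}
For the leapfrog scheme, the centred velocity $(u^{k+1}-u^{k-1})/2\Delta t$ is the image of the second component of $z^k$ under $(I-\Delta t^2\Ah/4)^{1/2}=I+O(\gamma^2)$. For small $\gamma$ it may therefore be used in place of that component.
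\end{remark}

\subsection{Proof of Theorem \ref{thB}}

The transfer of observability to discrete time is due to Ervedoza, Zheng and Zuazua \cite{EZZ} and, with sharp times, to Ervedoza and Zuazua \cite{EZ15}. Here it follows directly from Lemma \ref{lemA3}. Let $\omega(\lambda)=F(\lambda\Delta t)/\Delta t$. By Poisson's formula, the form $\Delta t\sum_k\chi(k\Delta t)^2\|C_hz^k\|^2$ has the kernel
$$\sum_{l\in\Z}k_0\big(\omega(\lambda)-\omega(\lambda')+2\pi l/\Delta t\big).$$
Let $\delta=\gamma+\Delta t$ be small. For $|\lambda|,|\lambda'|\le\gamma/\Delta t+1$ we have $\omega'=1+O(\delta)$, and hence $\omega(\lambda)-\omega(\lambda')=(1+O(\delta))(\lambda-\lambda')$. Since $k_0$ is a Schwartz function, the term $l=0$ differs from $k_0(\lambda-\lambda')$ by $O(\delta\langle\lambda-\lambda'\rangle^{-2})$. The other terms add up to $O(\Delta t^3)=O(\Delta t\langle\lambda-\lambda'\rangle^{-2})$. The same bounds hold after applying $\partial_\lambda$, $\partial_{\lambda'}$ or both. By Lemma \ref{lemA3}, the form differs from $\mathcal Q_h(z^0)$ by at most $M\delta\|z^0\|^2$. The lower bound now follows from \eqref{claim}. The upper bound is obtained in the same way, with a cutoff equal to $1$ on $[0,\tau]$.\qed

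\section{Reconstruction by observers}\label{S5}

\subsection{Statement of the main result}

We replace the spectral filter by the numerical viscosity of T\'ebou and Zuazua \cite{TZ}. Let $V_h(u_1,u_2)=(0,h^2\Ah u_2)$. This operator is nonnegative and uniformly bounded on $X_h$. Set
$$A_h^\pm=\pm A_h-C_h^*C_h-V_h,\qquad\T^\pm_{h,t}=e^{tA_h^\pm},\qquad\Lb_{h,\tau}=\T^-_{h,\tau}\T^+_{h,\tau}.$$
Given discrete data $y_h$, square integrable on $(0,\tau)$, the observers and the reconstructed state are defined by
\begin{gather*}
\dot z^+=A_h^+z^++C_h^*y_h,\quad z^+(0)=0,\qquad\quad-\dot z^-=A_h^-z^-+C_h^*y_h,\quad z^-(\tau)=z^+(\tau),\\
z_{0,h}^N=\sum_{n=0}^N\Lb_{h,\tau}^nz^-(0).
\end{gather*}

\begin{theorem}\label{thC}
Under the assumptions of Theorem \ref{thA}, there exist $\eta<1$ and $h^*,M>0$ such that for all $h\in(0,h^*)$
\begin{equation}\label{contr}
\|\Lb_{h,\tau}\|=\|\T^\pm_{h,\tau}\|^2\le\eta .
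\end{equation}
Moreover, for all $N\ge0$, all $y_h$ and all $Z\in C^1([0,\tau],X_h)$,
\begin{equation}\label{err}
\|z_{0,h}^N-Z(0)\|\le\eta^{N+1}\|Z(0)\|+M\big(\|y_h-C_hZ\|_{L^2}+\|\dot Z-A_hZ\|_{L^1}+\|V_hZ\|_{L^1}\big).
\end{equation}
\end{theorem}

In particular, the damped schemes $\dot z=A_h^+z$ decay exponentially, uniformly in $h$.

To apply \eqref{err} we need to put the measurements on the grid. For a function $w$ on $\overline\Omega$, let $I_hw\in H_h$ be equal to $w$ at the nodes with $r>Rh$ and to zero at the others. Let $R_hw=\Ah^{-1}I_hA_0w$. Given the output $y$, define at the observed nodes
$$y_h^{\rm ex}(t,x)=y(t,x)\quad\text{(distributed case)},\qquad y_h^{\rm ex}(t,x)=\frac{\partial_hR_hr(x)}{\partial_nr(\pi x)}\,y(t,\pi x)\quad\text{(boundary case)}.$$
The factor in the second formula accounts for the roughness of the discrete boundary. It is computed by one elliptic solve.

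\begin{corollary}\label{cor}
Let $w\in C^\infty([0,\tau]\times\overline\Omega)$ solve \eqref{wave}. There is a constant $M_w$ such that for all $h\in(0,h^*)$, all $N\ge0$ and all $y_h$
$$\big\|z_{0,h}^N-(I_hw(0),I_h\dot w(0))\big\|\le M_w(\eta^N+h^\sigma)+M\|y_h-y_h^{\rm ex}\|_{L^2},$$
with $\sigma=1/2$ in the distributed case and $\sigma=1/4$ in the boundary case.
\end{corollary}

These exponents only measure the consistency of the roughest schemes allowed, and we have not tried to optimize them. For a more accurate scheme, \eqref{err} returns its consistency error without loss.

\subsection{Proof of Theorem \ref{thC}}

In the boundary case we need a bound on the transfer function. It is a discrete counterpart of the well-posedness of the Dirichlet control system, see Ammari \cite{Amm}.

\begin{proposition}\label{transfer}
If $\Re s=1$ and $|s|\le\gamma_0/h$, then
$$\|C_h(s-A_h)^{-1}\|^2\le\|C_h(s-A_h)^{-1}C_h^*\|\le M .$$
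\end{proposition}

\begin{proof}
The resolvent $E=(s-A_h)^{-1}$ satisfies $E+E^*=2EE^*$, which gives the first inequality. The second is obvious in the distributed case. In the boundary case, let $\partial_h^*$ be the adjoint of $\partial_h$ for $m_h$ and $\langle\cdot,\cdot\rangle_\Gamma$. Then $C_h^*y=(\Ah^{-1}\partial_h^*y,0)$, with $y$ extended by zero. Set $G=(\Ah+s^2)^{-1}$ and $L=1/|s|$. The operator $C_hEC_h^*$ is a compression of $s^{-1}\partial_h(\Ah^{-1}-G)\partial_h^*$. It suffices to show that
\begin{equation}\label{goal}
\|\partial_h(\Ah^{-1}-G)\partial_h^*\|\le M/L .
\end{equation}

First, let $L\in[h,1]$ be arbitrary and let $|F(\lambda^2)|\le M\lambda^{-2}(1+L^2\lambda^2)^{-1}$. We cut the spectrum of $\Ah^{1/2}$ into unit intervals below $\gamma_0/h$, where we use \eqref{hidden}, and a remainder, where we use \eqref{crude}. This gives
\begin{equation}\label{func}
\|\partial_hF(\Ah)\partial_h^*\|\le M\sum_{j\ge0}\frac1{1+L^2j^2}+\frac Mh\,\frac{h^2}{L^2}\le\frac ML .
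\end{equation}
The choice $F(\lambda^2)=(\lambda^2+L^2\lambda^4)^{-1}$ yields the trace inequality
\begin{equation}\label{tr}
\|\partial_hu\|_\Gamma^2\le M\big(L^{-1}\|Du\|_h^2+L\|\Ah u\|_h^2\big),\qquad h\le L\le1 .
\end{equation}

We return to $L=1/|s|$ and $\theta=\theta_L$. Write $s=1+i\lambda$ and let $u=Gf'$. Then
$$k_h(u,u)+|s|^2m_h(u,u)=\Re\big(\bar s\,m_h(f',u)\big)\le ML^{-1}\|\theta^{-1}f'\|_h\|\theta u\|_h .$$
Proposition \ref{layer}, applied with $f=-(1+2i\lambda)u$, therefore gives
\begin{equation}\label{lap}
\|\theta Gf'\|_h\le ML^{-1}\|\theta^{-1}f'\|_h .
\end{equation}

Next let $G_0=(\Ah+KL^{-2})^{-1}$ and $u=G_0f$. We test the equation with $\theta^2u$. If the constant $K$ is fixed large enough, \eqref{ims} gives
$$\|\theta\Ah u\|_h+L^{-1}\|\theta Du\|_h+L^{-2}\|\theta u\|_h\le M\|\theta f\|_h .$$
We apply \eqref{tr} and \eqref{prod} to $\phi(r/L)u$, where $\phi\in C_c^\infty(\R)$ equals $1$ on $[-1,1]$. Since $\theta\ge L^{-3/2}/M$ at the nodes involved, we obtain the first of the estimates
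\begin{equation}\label{G0}
\|\partial_hG_0f\|_\Gamma\le ML^2\|\theta f\|_h,\qquad\|\theta^{-1}G_0\partial_h^*y\|_h\le ML^2\|y\|_\Gamma .
\end{equation}
The second follows by duality: take $f=\theta^{-2}G_0\partial_h^*y$ and use \eqref{ims} for $\theta^{-1}$.

Finally, with $c=KL^{-2}-s^2=O(L^{-2})$, the resolvent identity gives
$$\Ah^{-1}-G=(\Ah^{-1}-G_0-cG_0^2)-c^2G_0GG_0 .$$
The first term is covered by \eqref{func}. By \eqref{lap} and \eqref{G0}, the second contributes at most $ML^{-4}L^2L^{-1}L^2=M/L$. This proves \eqref{goal}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thC}]
As in Haraux \cite{Har}, we compare the damped and undamped motions. Let $z(t)=\T^+_{h,t}z_0$. Then
$$\|z_0\|^2-\|z(\tau)\|^2=2\cD,\qquad\cD=\int_0^\tau\big(\|C_hz\|^2+\langle V_hz,z\rangle\big)dt .$$
Set $F=\mathbf 1_{[0,\tau]}(C_h^*C_h+V_h)z$ and $Y(t)=C_h\int_{-\infty}^te^{(t-t')A_h}F(t')\,dt'$. On $[0,\tau]$ we have $C_he^{tA_h}z_0=C_hz+Y$. The Laplace transform of $Y$ is $C_h(s-A_h)^{-1}\widehat F(s)$. By Plancherel's theorem on $\Re s=1$, Proposition \ref{transfer} and \eqref{crude},
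$$\|\Theta_h(e^{-t}Y)\|_{L^2}^2\le M\cD,\qquad\|e^{-t}Y\|_{L^2}^2\le Mh^{-2}\cD .$$
Since $[\Theta_h,\chi e^t]$ is $O(h)$ on $L^2$, we get $\|\Theta_h(\chi Y)\|_{L^2}^2\le M\cD$. Then \eqref{obs3} gives
\begin{equation}\label{low}
\|\Pi_{\gamma/h}z(t)\|^2\le M(\cD+h\|z_0\|^2)
\end{equation}
for $t=0$. Duhamel's formula and the dual form of the upper bound in \eqref{obs} extend \eqref{low} to $t\in[0,\tau]$.

Now let $(u_1,u_2)=(I-\Pi_{\gamma/h})z$. The viscosity gives $\int_0^\tau m_h(u_2,u_2)dt\le\gamma^{-2}\cD$. At these frequencies $m_h\le(h/\gamma)^2k_h$. Hence $|m_h(u_1,u_2)|\le Mh\|z_0\|^2$ and
$$\frac d{dt}m_h(u_1,u_2)=m_h(u_2,u_2)-k_h(u_1,u_1)+O(h\|F\|\,\|z_0\|).$$
As $\int\|F\|^2dt\le M\cD/h$, we deduce that $\int_0^\tau k_h(u_1,u_1)dt\le M(\cD+h\|z_0\|^2)$. With \eqref{low},
$$\tau\|z(\tau)\|^2\le\int_0^\tau\|z\|^2dt\le M(\cD+h\|z_0\|^2).$$
For small $h$, the energy identity then yields $\|z_0\|^2\le M\cD$. This proves \eqref{contr}, because $\T^-_{h,\tau}=(\T^+_{h,\tau})^*$.

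The differences $e^\pm=z^\pm-Z$ satisfy
$$\pm\dot e^\pm=A_h^\pm e^\pm+C_h^*(y_h-C_hZ)-V_hZ\mp(\dot Z-A_hZ),$$
with $e^+(0)=-Z(0)$ and $e^-(\tau)=e^+(\tau)$. In the energy estimate, the term containing $C_h^*$ is absorbed by the dissipation $\|C_he^\pm\|^2$. Hence $z^-(0)=(I-\Lb_{h,\tau})Z(0)+e$, where $\|e\|$ is at most $M$ times the bracket in \eqref{err}. Applying $\sum_{n\le N}\Lb_{h,\tau}^n$, whose norm is at most $1/(1-\eta)$, we obtain \eqref{err}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
In this proof constants may depend on $w$. Let $\Psi\in C_c^\infty(\R^d)$ vanish on $\partial\Omega$. Then $\Psi_h-I_h\Psi$ is $O(h^2)$ at the nodes with $r>Rh$, and $O(h)$ at the $O(h^{1-d})$ others. Moreover $\cK\Psi-\cM A_0\Psi=O(h)$. By Lemma \ref{lemA2}, for $u\in H_h$,
$$|k_h(u,I_h\Psi)-m_h(u,I_hA_0\Psi)|\le Mh^{1/2}\|Du\|_h ,$$
and so $\|D(R_h\Psi-I_h\Psi)\|_h\le Mh^{1/2}$. We take $Z=(R_hw,R_h\dot w)$ in \eqref{err}. Then
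$$\dot Z-A_hZ=(0,R_h\ddot w-I_h\ddot w)=O(h^{1/2}),\qquad V_hZ=(0,h^2I_hA_0\dot w)=O(h^2).$$
In the distributed case, $C_hZ-y_h^{\rm ex}=O(h^{1/2})$ and we are done.

In the boundary case, write $w=\phi r$ with $\phi$ smooth, so that $y=\phi\,\partial_nr$. Let $u=R_hw-\phi R_hr$. Since $I_hw=\phi I_hr$, we have $\|Du\|_h=O(h^{1/2})$. By \eqref{prod}, $\|\Ah u\|_h=O(1)$. Inequality \eqref{tr} with $L=h^{1/2}$ gives $\|\partial_hu\|_\Gamma=O(h^{1/4})$. Finally, $\partial_h(\phi R_hr)$ differs from $(\phi\circ\pi)\,\partial_hR_hr$ by at most $Mh^{-1/2}\|R_hr\|_{h,\Sigma_h}=O(h^{1/2})$ in norm. Thus $C_hZ-y_h^{\rm ex}=O(h^{1/4})$.
\end{proof}

\section*{Appendix}
\renewcommand{\thesection}{A}
\setcounter{equation}{0}
\setcounter{theorem}{0}

\begin{lemma}\label{lemA1}
Let $u\in H_h$.
\begin{enumerate}
\item For $e\in\Z^d$ with $|e|\le2R$, $|\delta_e\tilde u(x)|\le M\max_{|y-x|\le Mh}Du(y)$. For $e\in\R^d$, $\|\tilde u(\cdot+e)-\tilde u\|\le M(|e|+h)\|Du\|_h$. For $\ell\ge h$,
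\begin{equation}\label{hardy}
\Big\|\frac u{h+|r|}\Big\|_h\le M\|Du\|_h,\qquad\|u\|_{h,\{r\le\ell\}}\le M\ell\,\|Du\|_{h,\{r\le M\ell\}} .
\end{equation}
\item If $h/L$ is small enough and $\theta$ is $\theta_L$ or $\theta_L^{-1}$, then
\begin{equation}\label{ims}
\Re k_h(u,\theta^2u)\ge\frac1M\|\theta Du\|_h^2-\frac M{L^2}\|\theta u\|_h^2,\qquad\Re m_h(u,\theta^2u)\ge\frac1M\|\theta u\|_h^2 .
\end{equation}
\item If $\phi$ is smooth and $\phi_j(x)=\sup_{|y-x|\le Rh}|\nabla^j\phi(y)|$, then
\begin{equation}\label{prod}
\|\Ah(\phi u)\|_h\le M\big(\|\phi_0\Ah u\|_h+\|\phi_1Du\|_h+\|(\phi_1+\phi_2)u\|_h\big).
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
1. Keep the values of $u$ at the nodes with $r>Rh$, and extend by zero to $h\Z^d$. The increment of this function along a lattice edge is either zero or bounded by $hDu$ at one of the endpoints. This gives the first two claims. Its multilinear interpolant belongs to $H^1_0(\Omega)$. We apply to it Hardy's inequality and the Poincar\'e inequality in a boundary strip. At the remaining nodes $|u|\le hDu$, and \eqref{hardy} follows.

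2. Let $\Delta_{xy}=(\theta(x)-\theta(y))^2\Re(u(x)\overline{u(y)})$. Expanding the sums gives
\begin{align*}
k_h(\theta u,\theta u)-\Re k_h(u,\theta^2u)&=\tfrac12h^{d-2}\sum k_{xy}\Delta_{xy},\\
\Re m_h(u,\theta^2u)-m_h(\theta u,\theta u)&=\tfrac12h^d\sum m_{xy}\Delta_{xy}.
\end{align*}
For $|x-y|\le Rh$ we have $|\theta(x)-\theta(y)|\le M(h/L)\theta(x)$. In particular $\|\theta Du\|_h\le M\|D(\theta u)\|_h+ML^{-1}\|\theta u\|_h$. It remains to apply (H2) to $\theta u$.

3. The operator $\Ah$ is the stiffness matrix multiplied by the inverse of the mass matrix, which is local, bounded and uniformly invertible. The commutator of the stiffness matrix with $\phi$, applied to $u$, takes at $x$ the value
$$h^{-2}\sum_yk_{xy}(\phi(x)-\phi(y))u(y)=O(\phi_1Du)+u(x)\,h^{-2}\sum_yk_{xy}(\phi(x)-\phi(y)).$$
If $r(x)>2Rh$, the factor of $u(x)$ is $O(\phi_1+\phi_2)$, by (H3) and $\kappa_\alpha=\kappa_{-\alpha}$. Otherwise it is $O(\phi_1/h)$, and $|u(x)|\le hDu(x)$.
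\end{proof}

\begin{lemma}\label{lemA2}
Let $u\in H_h$ and $\Psi\in L^2(\R^d)\cap H^1(\Sigma_h)$. Then
\begin{align*}
|k_h(u,\Psi_h)-\langle\cK\tilde u,\Psi\rangle|&\le Mh\|Du\|_h\max_{\alpha\in S}\|\delta_\alpha\Psi\|+Mh^{-1}\|u\|_{h,\Sigma_h}\|\nabla\Psi\|_{L^2(\Sigma_h)},\\
|m_h(u,\Psi_h)-\langle\cM\tilde u,\Psi\rangle|&\le Mh\|u\|_h\|\Psi\|+M\|u\|_{h,\Sigma_h}\|\Psi\|_{L^2(\Sigma_h)} .
\end{align*}
\end{lemma}

\begin{proof}
We have
$$\langle\cK\tilde u,\Psi\rangle=\frac1{2h^2}\sum_{\alpha\in S}\sum_{x\in h\Z^d}\int_{Q_x}\kappa_\alpha(\cdot+\tfrac{h\alpha}2)\,\big(\tilde u(\cdot+h\alpha)-\tilde u\big)\,\overline{\big(\Psi(\cdot+h\alpha)-\Psi\big)} .$$
If $r(x)>2Rh$, replacing the coefficient by $k_{x,x+h\alpha}$ produces exactly the term $(x,x+h\alpha)$ of $k_h(u,\Psi_h)$. By (H3) this changes the coefficient by $O(h)$, which accounts for the first error term. All the other nonzero terms, in both expressions, only involve values of $u$ and increments of $\Psi$ along segments of length $O(h)$ in $\Sigma_h$. They account for the second error term. The estimate for the mass is proved in the same way, from
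$$m_h(u,v)=h^d\sum_x\Big(\sum_ym_{xy}\Big)u(x)\overline{v(x)}-\frac{h^d}2\sum_{x,y}m_{xy}(u(x)-u(y))\overline{(v(x)-v(y))},$$
where $x$ and $y$ run over $\Omega_h$.
\end{proof}

The last lemma is a variant of the wave packet arguments of \cite{RTTT,EZZ,Mil}.

\begin{lemma}\label{lemA3}
Let $\Lambda$ be self-adjoint on a finite dimensional Hilbert space, and write $z=\sum_\lambda z_\lambda$ for the decomposition along its eigenspaces. Let $C$ be a linear map into a Hilbert space, such that $\|Cz\|\le K\|z\|$ whenever the frequencies of $z$ lie in an interval $[j,j+1)$, $j\in\Z$. Let $k(\lambda,\lambda')$ be a smooth kernel such that
$$|k|+|\partial_\lambda k|+|\partial_{\lambda'}k|+|\partial_\lambda\partial_{\lambda'}k|\le\delta\,\langle\lambda-\lambda'\rangle^{-2}$$
when $\lambda$ and $\lambda'$ are within distance $1$ of the spectrum. Then, with an absolute constant $M$,
$$\Big|\sum_{\lambda,\lambda'}k(\lambda,\lambda')\langle Cz_\lambda,Cz_{\lambda'}\rangle\Big|\le M\delta K^2\|z\|^2 .$$
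In particular, $\int_{-T}^T\|Ce^{it\Lambda}z\|^2dt\le M_TK^2\|z\|^2$ for every $T>0$.
\end{lemma}

\begin{proof}
On $[j,j+1)\times[l,l+1)$, apply the fundamental theorem of calculus in each variable, starting from the corner $(j,l)$. This writes $k$ as a superposition of indicator functions of subrectangles, with total weight at most $M\delta\langle j-l\rangle^{-2}$. Let $z^{[j]}$ be the component of $z$ with frequencies in $[j,j+1)$. Each indicator function contributes at most $K^2\|z^{[j]}\|\,\|z^{[l]}\|$, and we sum over $j$ and $l$ by Young's inequality. For the last assertion take $k=\int f(t)e^{it(\lambda-\lambda')}dt$, where $f\in C_c^\infty(\R)$ and $f\ge\mathbf 1_{[-T,T]}$.
\end{proof}

\end{document}
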